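\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\mypar}[1]{\medskip\noindent{\bfseries #1.}~}

\title{Deterministic Distributed $(2\Delta-1)$-Edge Coloring\\ in $\tO(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Edge coloring with $2\Delta-1$ colors is one of the four classical
symmetry-breaking problems of distributed computing. On $n$-vertex graphs of
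maximum degree $\Delta$, the best published deterministic algorithms in the
LOCAL model take $O(\log^{12}\Delta+\log^*n)$ or $\tO(\log^{5/3}n)$ rounds. We
give a deterministic algorithm that takes $\tO(\log\log\Delta)+O(\log^*n)$
rounds, an exponential improvement in both parameters. Thus, as a function of
$n$, the problem is exponentially easier for deterministic algorithms than
maximal matching and maximal independent set. Through a known reduction, the
result also settles the complexity of $(2\Delta-2)$-edge coloring on general
graphs: it is $\Theta(\log n)$ deterministically and $\Theta(\log\log n)$ with
randomness. Our starting point is an idea of Ghosh and Stoeckl from low-memory
online edge coloring: if randomly permuted palettes are cut into blocks, then
Hall's condition holds for every choice of blocks. We turn this into
deterministic protocols between the two endpoints of an edge.
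\end{abstract}

\section{Introduction}

An edge coloring is proper if edges with a common endpoint get different
colors. A simple graph of maximum degree $\Delta$ has such a coloring with
$\Delta+1$ colors \cite{Viz64}. With $2\Delta-1$ colors the task becomes
greedy, since every partial coloring extends to a complete one.

In a communication network, an edge coloring is a schedule in which no node
uses two links at once, and the nodes would like to compute it themselves. The
LOCAL model \cite{Lin92} measures how many rounds of communication this takes.
Together with $(\Delta+1)$-vertex coloring, maximal matching and maximal
independent set, $(2\Delta-1)$-edge coloring has been a benchmark for this
model from the start \cite{BE13}. It is also the smallest palette for which one
can hope for a very fast algorithm: with $2\Delta-2$ colors, deterministic
algorithms need $\Omega(\log_\Delta n)$ rounds \cite{CHLPU20}.

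The complexity of the problem has remained wide open. The only published lower
bound is Linial's $\Omega(\log^*n)$. The best deterministic upper bounds are
$O(\log^{12}\Delta+\log^*n)$ \cite{BBKO22} and $\tO(\log^{5/3}n)$ \cite{GG24}.
The latter comes from an algorithm for maximal independent set, a problem that
needs $\Omega(\log n/\log\log n)$ rounds \cite{BBHORS21}. Does edge coloring
face a similar logarithmic barrier, in $\Delta$ or in $n$? We show that it does
not.

\subsection{Our Results and Contributions}

Table~\ref{tab:results} compares our results with earlier bounds. Here $\tO(f)$
hides factors polylogarithmic in $f$.

\begin{table}[h]
\centering
\begin{tabular}{llll}
\toprule
Colors & Algorithm & Rounds & Reference\\
\midrule
$2\Delta-1$ & Deterministic & $O(\log^{12}\Delta+\log^*n)$ & \cite{BBKO22}\\
$2\Delta-1$ & Deterministic & $\tO(\log\log\Delta)+O(\log^*n)$ & Theorem~\ref{thm:main}\\[1mm]
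$2\Delta-1$ & Deterministic & $\tO(\log^{5/3}n)$ & \cite{GG24}\\
$2\Delta-1$ & Deterministic & $\tO(\log\log n)$ & Corollary~\ref{cor:n}\\[1mm]
$2\Delta-1$ & Randomized & $\tO(\log^{5/3}\log n)$ & \cite{GG24}\\
$2\Delta-1$ & Randomized & $\tO(\log\log\log n)$ & Corollary~\ref{cor:n}\\[1mm]
$2\Delta-2$ & Deterministic & $\tO(\log^{5/3}n)$ & \cite{JMS25}\\
$2\Delta-2$ & Deterministic & $O(\log n)$, optimal & Corollary~\ref{cor:fewer}\\[1mm]
$2\Delta-2$ & Randomized & $\tO(\log^{5/3}\log n)$ & \cite{JMS25}\\
$2\Delta-2$ & Randomized & $O(\log\log n)$, optimal & Corollary~\ref{cor:fewer}\\
\bottomrule
\end{tabular}
\caption{Edge coloring of general graphs in the LOCAL model.}\label{tab:results}
\end{table}

\begin{theorem}[Formalized in Theorem~\ref{thm:formal}]\label{thm:main}
A $(2\Delta-1)$-edge coloring can be computed deterministically in
$\tO(\log\log\Delta)+O(\log^*n)$ rounds of the LOCAL model.
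\end{theorem}

\begin{corollary}\label{cor:n}
A $(2\Delta-1)$-edge coloring can be computed in $\tO(\log\log n)$ rounds
deterministically, and in $\tO(\log\log\log n)$ rounds with high probability.
\end{corollary}

Jakob, Maus and Schager \cite{JMS25} reduced $(2\Delta-2)$-edge coloring to
$(2\Delta-1)$-edge coloring. This gave the optimal $O(\log n)$ bound for
$\Delta\le 2^{O(\log^{1/12}n)}$. Our theorem removes the restriction.

\begin{corollary}\label{cor:fewer}
Over all $n$-vertex graphs with $\Delta\ge3$, the round complexity of
$(2\Delta-2)$-edge coloring is $\Theta(\log n)$ for deterministic algorithms
and $\Theta(\log\log n)$ for randomized ones.
\end{corollary}

We do not close the gap between Theorem~\ref{thm:main} and the
$\Omega(\log^*n)$ lower bound.

\mypar{Permutations and blocks}
The deterministic vertex-arrival algorithm of Ghosh and Stoeckl \cite{GS23}
gives each vertex a random permutation of the palette, cut into blocks. An
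arriving vertex matches its edges to colors from the current blocks of its
neighbors. Hall's condition fails so rarely that a union bound covers every
state the neighbors could be in, so one fixed choice of permutations always
works.

We use this idea on bipartite graphs, whose sides we call \emph{clients} and
\emph{servers}. A client cuts the list of each of its edges into blocks so that
\emph{every} choice of one block per edge suits it. Each server then chooses
blocks that suit the server. Repeating this exchange colors, in
$O(\log^*\Delta)$ rounds, any set of edges whose lists are a constant factor
longer than necessary (Section~\ref{sec:slack}). That lets us halve the degree
of the uncolored graph, but about $\log\Delta$ halvings would be needed.

\mypar{Going below $\log\Delta$}
Suppose that servers have degree at most $b$ and clients have a much larger
degree $r$. Each server defers a $1/\lambda$ fraction of its edges. A client
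with mostly deferred edges survives to the next stage, where the server degree
is $b/\lambda$. Every other client must color all its edges now, and the
deferred edges give it only $b/\lambda$ spare colors.

Two tools make this possible. First, each client has saved a \emph{pool} of
almost $r$ colors that overlaps little with the pools of nearby clients. Pool
colors are easy to use. Second, the client obtains the few colors it still
lacks by sending many more requests than it needs answered. Our main new lemma
(Lemma~\ref{lem:request}) shows that polynomially many requests in $\lambda$
per missing color suffice, and that all can be sent at once. Its proof again
has the client offer a menu on which every choice is good for it.

The pools become sparser in each stage, which lets $\lambda$ grow to
$\lambda^{1.01}$. So $O(\log\log\Delta)$ stages suffice
(Section~\ref{sec:unbalanced}). Section~\ref{sec:general} creates the initial
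imbalance between clients and servers in an arbitrary graph.

\subsection{Related Work}

\mypar{Greedy edge coloring}
The dependence on $\Delta$, with an additive $O(\log^*n)$, was improved from
$O(\Delta)$ \cite{PR01} to $2^{O(\sqrt{\log\Delta})}$ \cite{Kuh20}, to
quasi-polylogarithmic \cite{BKO20}, and to polylogarithmic \cite{BBKO22}. As a
function of $n$, the first deterministic polylogarithmic algorithm is due to
Fischer, Ghaffari and Kuhn \cite{FGK17}. Randomized algorithms take
$O(\log^*n)$ rounds once $\Delta\ge\log^2n$ \cite{EPS15}. For
$(\Delta+1)$-vertex coloring, Fuchs and Kuhn \cite{FK26} recently obtained
$O(\sqrt\Delta+\log^*n)$ rounds.

\mypar{Fewer colors}
Recent deterministic algorithms use palettes well below $2\Delta$, or small
messages, in polylogarithmically many rounds \cite{BMV26,CD26,MNS26}. Below
$2\Delta-1$ colors, the lower bound of \cite{CHLPU20} applies.

\mypar{Earlier ideas that we use}
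Shrinking lists while preserving colorability is a deterministic relative of
palette sparsification \cite{ACK19}. Halving the degree by coloring subgraphs
with long lists is standard \cite{Bar16,FHK16,BKO20}; we use Kuhn's defective
edge coloring for it \cite{Kuh09}. The set family behind our pools follows
Linial \cite{Lin92} and Maus and Tonoyan \cite{MT20}. The counting in
Lemma~\ref{lem:request} resembles the use of spread set systems in
\cite{ALWZ21}.

\section{Preliminaries}

\subsection{Notation}

We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $[k]$
for $\{1,\dots,k\}$. Graphs are simple, and all colors come from $[2\Delta-1]$.
We assume that $\Delta$ exceeds a sufficiently large constant; otherwise the
algorithm of \cite{PR01} takes $O(\log^*n)$ rounds. In particular, $\log^2\Delta$
exceeds any fixed multiple of $\ln\Delta$. An edge written $e=xy$ has client $x$
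and server $y$.

We use the Chernoff bound in the following form. If $X_1,\dots,X_k\in[0,t]$ and
their conditional means given the past always sum to at most $\mu$, then
$\Pr[\sum X_i\ge(1+\eps)\mu]\le\exp(-\eps^2\mu/(3t))$ for $0<\eps\le1$.

\subsection{Basic Definitions}

\begin{definition}
An \emph{instance} is a bipartite graph of uncolored edges in which each vertex
knows whether it is a client or a server. Each edge $e=xy$ has a list $L_e$ that
contains no color of an adjacent colored edge and satisfies
\begin{equation}\label{eq:greedy}
|L_e|\ge\deg(x)+\deg(y)-1,
\end{equation}
where degrees are taken in the instance. When an edge is colored, it leaves the
instance and its color is deleted from the adjacent lists. This preserves
\eqref{eq:greedy}. Isolated vertices are discarded.

In a \emph{$(d,b)$-instance}, $d$ and $b$ are powers of two, every client has
degree exactly $d$, and every server has degree at most $b$.
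\end{definition}

\begin{definition}
A set $F$ of edges of an instance has \emph{slack} $s$ if
$|L_e|\ge\deg_F(x)+\deg_F(y)-1+s$ for all $e=xy\in F$. By \eqref{eq:greedy},
this holds if each edge of $F$ is adjacent to $s$ edges of the instance outside
$F$.
\end{definition}

\begin{definition}
To \emph{deal} a list of size $s$ in blocks of size $t$ is to order it by a
permutation and cut off $\lfloor s/t\rfloor$ disjoint blocks of $t$ consecutive
colors. A \emph{selection} consists of one block $B_e$ for each edge $e$ under
consideration.
\end{definition}

\subsection{Models}

In the LOCAL model, vertices have distinct $O(\log n)$-bit identifiers and know
$n$ and $\Delta$. In each round they exchange arbitrary messages with their
neighbors and perform arbitrary computation. Our algorithm is deterministic.
Probability is used only to show that some finite object exists, which a vertex
then finds by exhaustive search. We need two known algorithms.

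\begin{fact}[\cite{Lin92}]\label{fact:linial}
In $O(\log^*n)$ rounds one can compute labels in $[O(\Delta^4)]\subseteq[\Delta^5]$
that differ for any two vertices at distance at most $2$. In the same time one
can $3$-color the edges of any subgraph of maximum degree $2$.
\end{fact}

\begin{fact}[\cite{Kuh09,KS18}; see also \cite{FGGKR23}]\label{fact:defective}
Given a graph with nonnegative edge weights, a proper vertex coloring with $q$
colors, and $\delta>0$, one can partition the vertices into $O(\delta^{-2})$
classes in $O(\log^*q)$ rounds so that the following holds. At each vertex, the
edges that stay inside its class carry at most a $\delta$ fraction of its total
edge weight.
\end{fact}

The labels of Fact~\ref{fact:linial} are computed once, at the start.

\section{Edge coloring with slack}\label{sec:slack}

\begin{lemma}[Coloring by dealing]\label{lem:deal}
There is a constant $\eta_0>0$ such that the following holds for
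$0<\eta\le\eta_0$. Suppose that each edge of a bipartite graph has a list of
exactly $s$ colors. Suppose that each color lies in at most $(1-\eta)s$ lists at
any client, and in at most $\eta^3s$ lists at any server. Then the edges can be
properly colored from their lists in $O(\log^*\Delta)$ rounds.
\end{lemma}

\begin{proof}
Put $K=1/\eta$. We choose $\eta_0$ so that $K$ is large enough for the
inequalities below. The algorithm repeatedly replaces the lists by shorter ones,
whose common size we still call $s$. We keep nondecreasing numbers $\alpha$ and
$\xi$ such that a color lies in at most $\alpha s$ lists at a client and in at
most $\xi s$ lists at a server. Initially $\alpha=1-\eta$ and $\xi=\eta^3$. We
will check that $\alpha\le1-\eta/2$ and $\xi\le2\eta^3$ throughout.

At a client, consider the incidence graph between its edges and the colors in
their lists. It has maximum degree at most $s$. For a set $T$ of edges and a set
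$U$ of colors, call $(T,U)$ \emph{connected} if $T\cup U$ induces a connected
subgraph. By the standard bound on the number of connected subgraphs, a given
edge belongs to at most $(3s)^j$ connected pairs with $|T|+|U|\le j$.

\mypar{Shrinking the lists}
While $s>K^{12}$, run Algorithm~\ref{alg:shrink} with
\[
\eps=\eta/\ln s,\qquad t=\lceil K^6\ln^3s\rceil,\qquad s'=\lfloor(1-\eps)t\rfloor .
\]
These satisfy $t\le s^{2/3}$, $\;2t/s\le\eps$, $\;\eps t\ge2$, and
$\eps^2\eta^3t\ge K\ln s$.

\begin{algorithm}[htb]
\caption{Shrinking the lists from size $s$ to size $s'$}\label{alg:shrink}
\begin{algorithmic}[1]
\State Each client deals its lists in blocks of size $t$ so that every selection satisfies \eqref{eq:cut}.
\State Each server selects blocks so that each color lies in at most $(1+\eps)^2\xi t$ of them.
\State Each client keeps $s'$ colors of each selected block, keeping no color more than $\lceil\alpha t\rceil$ times.
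\end{algorithmic}
\end{algorithm}

The condition in Line~1 is that, for all sets $T$ of the client's edges and all
sets $U$ of colors,
\begin{equation}\label{eq:cut}
\sum_{e\in T}|B_e\cap U|\le\eps t|T|+\alpha t|U|.
\end{equation}
Both sides add over connected components. So if some pair violates
\eqref{eq:cut}, then a connected pair does. Such a pair has $k=|T|\ge1$ and
$|U|\le2k$, since $\alpha\ge1/2$.

Deal with independent uniform permutations. For a fixed selection, the left side
has mean at most $(t/s)\,\alpha s|U|=\alpha t|U|$. Hoeffding's inequality for
sampling without replacement \cite{Hoe63} bounds the probability of a violation
by $\exp(-2\eps^2tk)\le s^{-2Kk}$. There are at most $s^k$ selections on $T$.
Since
\[
\sum_{k\ge1}3^k(3s)^{3k}s^ks^{-2Kk}\le\tfrac12,
\]
the local lemma (Lemma~\ref{lem:lll} with $\gamma=1$) gives permutations with no
violation.

For Line~2, let the server select blocks independently and uniformly. The
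expected number of selected blocks that contain a given color is at most
$\xi s/\lfloor s/t\rfloor\le(1+\eps)\xi t$. It exceeds the allowed value with
probability at most $\exp(-\eps^2\xi t/3)\le s^{-K/3}$. Each of these events
involves at most $s$ edges, and each edge is involved in at most $s$ events. So
Lemma~\ref{lem:lll} applies with $\gamma=1/s$.

For Line~3, form a flow network. The source has an arc of capacity $s'$ to each
edge, each edge has a unit arc to each color of its block, and each color has an
arc of capacity $\lceil\alpha t\rceil$ to the sink. Suppose that the client has
$m$ edges. A cut with $T\cup U$ on the source side has capacity
\[
s'(m-|T|)+t|T|-\sum_{e\in T}|B_e\cap U|+\lceil\alpha t\rceil|U|\ge s'm
\]
by \eqref{eq:cut}. An integral maximum flow gives the required sublists.

As $s'\ge(1-2\eps)t$, the new lists satisfy our requirement with $\alpha$ and
$\xi$ multiplied by $1+6\eps$. Each step multiplies $\ln s$ by at most $2/3$, so
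the values of $\eps$ sum to at most $3\eta/(12\ln K)\le\eta/24$. The total factor
is therefore at most $\exp(\eta/4)\le1+\eta/2$, which proves the bounds on
$\alpha$ and $\xi$. If $\ln s\ge K$ then $s'\le\ln^{10}s$, and otherwise
$s'\le K^{12}$. Hence there are $O(\log^*\Delta)$ steps.

\mypar{The last step}
Now $s\le K^{12}$. Also $s\ge1/\xi\ge K^3/2$, because some color lies in some
list. Let $t=\lceil100K\ln K\rceil$. We claim that a client can deal in blocks
of size $t$ so that every selection has distinct representatives.

If Hall's condition fails, there is a connected pair with $|U|<|T|=k$ and
$B_e\subseteq U$ for all $e\in T$. The average of $|U\cap L_e|/s$ over $e\in T$
is at most $\alpha$. By the AM--GM inequality, a fixed selection from random
permutations has this property with probability at most
\[
\prod_{e\in T}\bigl(|U\cap L_e|/s\bigr)^t\le\alpha^{tk}\le K^{-50k}.
\]
Since $\sum_{k\ge1}3^k(3s)^{2k}s^kK^{-50k}\le1/2$, Lemma~\ref{lem:lll} proves the
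claim.

A server can select pairwise disjoint blocks. Indeed, under a uniform selection,
two given edges both get a given color with probability at most $4t^2/s^2$. Each
edge is involved in at most $\xi s^2$ such events, and
$\exp(2)\cdot4\xi t^2\le1/2$, so Lemma~\ref{lem:lll} applies with $\gamma=1$.
Finally each client colors its edges with distinct representatives of the
selected blocks.
\end{proof}

\begin{lemma}[Halving]\label{lem:halve}
Let $F$ have slack $s\ge0$ and maximum degree at most $D$. Then $F$ can be
colored in $O\bigl(\log(2+D/(s+1))\cdot\log^*\Delta\bigr)$ rounds.
\end{lemma}

\begin{proof}
Let $p=\lceil4\eta_0^{-3}\rceil$. Each vertex splits its edges of $F$ into $p$
groups of size at most $\lceil D/p\rceil$. The two group numbers of an edge put
it into one of $p^2$ classes, which we process in turn. If $D\le p$, each class
is a matching and can be colored at once.

Otherwise each class has maximum degree at most $2D/p\le\eta_0^3D/2$.
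Lemma~\ref{lem:deal} then colors all edges of the class that still have
$\lceil D/2\rceil$ colors in their lists. After the last class, every remaining
edge satisfies $\deg_F(x)+\deg_F(y)-1+s<D/2$. So the maximum degree has halved,
and no edge remains if $D/2\le s+1$. Repeat.
\end{proof}

Fix a power of two $u_0\ge\eta_0^{-3}$ such that $u^{2/3}+1\le u^{3/4}$ for all
$u\ge u_0$.

\begin{lemma}\label{lem:lopsided}
Suppose that clients have at most $D$ edges in $F$, servers have at most $b$,
and $s\ge u_0b$ is an integer. Suppose that each $e=xy\in F$ has a sublist of at
least $D+s+\deg_F(y)-1$ colors. Then $F$ can be colored from these sublists in
\[
O\Bigl(\Bigl(1+\log\frac{\log((D+s)/b)}{\log(s/b)}\Bigr)\log^*\Delta\Bigr)\text{ rounds.}
\]
\end{lemma}

\begin{proof}
We keep an integer $S$, initially $D+s$, such that each client has at most $S-s$
uncolored edges in $F$ and each sublist has at least $S+\deg_F(y)-1$ colors. Let
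$\eta=(b/S)^{1/3}\le\eta_0$ and $S'=\max(s,\lceil\eta S\rceil)$.

Each client picks $S-S'\le(1-\eta)S$ of its edges, or all of them if it has
fewer. Each server has at most $b=\eta^3S$ picked edges. So
Lemma~\ref{lem:deal} colors the picked edges, and the invariant then holds for
$S'$. Either $S'=s$, and we are done, or $S'/b\le(S/b)^{3/4}$.
\end{proof}

\section{Edge coloring on unbalanced bipartite graphs}\label{sec:unbalanced}

We begin with the request protocol. It lets a client collect nearly all the
colors that its servers cannot withhold, provided that the client can afford to
waste most of its edges.

\begin{lemma}[Requests]\label{lem:request}
Let $\lambda$ be an integer with $\log^2\Delta\le\lambda\le\Delta$. Consider a
bipartite graph of maximum degree at most $\Delta$ in which
\begin{itemize}
\item each client $x$ has an integer demand $n_x\ge1$ and at least $\lambda^{20}n_x$ edges;
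\item each server $y$ has a number $\theta_y$ with $\deg(y)\le\theta_y\le\Delta$;
\item each edge $e=xy$ has a set $N_e$ of colors with
$n_x-1+(1+\lambda^{-2})\theta_y\le|N_e|\le\lambda^3\theta_y$.
\end{itemize}
In $O(1)$ rounds one can grant colors from $N_e$ to some of the edges $e$, so
that the grants at each server are distinct and each client $x$ receives at
least $n_x$ different colors.
\end{lemma}

\begin{proof}
Put $W=\lambda^3$, $M=\Delta^{3W}$ and $\phi=\lambda^{-19}/2$. A \emph{word} for
$e=xy$ is a sequence $A$ of $w$ colors from $N_e$, where $2\le w\le W$ and
repetitions are allowed. Its \emph{weight} is
$\pi(A)=\lambda^{-10}\theta_y^{-w}$. A \emph{catalog} for $e$ is a set of words.
The protocol is Algorithm~\ref{alg:request}.

\begin{algorithm}[htb]
\caption{Collecting distinct colors by requests}\label{alg:request}
\begin{algorithmic}[1]
\State Each client sends a menu of $M$ catalogs over each of its edges.
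\State Each server chooses one catalog from each menu.
\State On each edge, the client requests at most one word from the chosen catalog.
\State Each server grants one color from each requested word, all grants being distinct.
\end{algorithmic}
\end{algorithm}

\mypar{Step 1: many words avoid any given family}
Fix $e=xy$ and a nonempty family $\cH$ of sets of fewer than $n_x$ colors. For a
sequence $A$ over $N_e$, let $q(A)$ be the fraction of sets in $\cH$ that contain
no color of $A$. Call $A$ \emph{good} if $q(A)\ge\phi$. We claim that the good
words have total weight at least $\lambda^4$.

Write $\theta=\theta_y$ and $\beta=\lambda^{-2}$. For $w\ge0$, let $m_w$ be
$\theta^{-w}$ times the number of good sequences of length $w$. Let $g_w$ be
$\theta^{-w}$ times the sum of $q(A)$ over these sequences. Then $g_w\le m_w$ and
$g_0=m_0=1$.

Each $S\in\cH$ has $|N_e\setminus S|\ge(1+\beta)\theta$, so
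\[
\sum_{c\in N_e}q(Ac)\ge(1+\beta)\theta\,q(A).
\]
The extensions $Ac$ that are not good contribute at most
$\phi|N_e|\le\phi\lambda^3\theta$ to this sum. Summing over good $A$ gives
\[
g_{w+1}\ge(1+\beta)g_w-\phi\lambda^3m_w .
\]
Suppose that $m_w\le\lambda^{14}$ for all $w\le W$. Then the last term is at most
$\beta/2$, and induction gives $g_w\ge(1+\beta/2)^w$. Hence
$m_W\ge\exp(\lambda/4)>\lambda^{14}$, a contradiction. So $m_w>\lambda^{14}$ for
some $w\le W$. This $w$ is at least $2$, because $m_1\le\lambda^3$. The good
words of length $w$ have weight $\lambda^{-10}m_w\ge\lambda^4$, as claimed.

\mypar{Step 2: the menus}
A client $x$ can find menus with two properties.
\begin{enumerate}
\item[(a)] Each word $A$ for $e$ lies in at most $2\pi(A)M$ catalogs of the menu of $e$.
\item[(b)] For every choice of one catalog per edge, $x$ can request words so
that each set of fewer than $n_x$ colors is disjoint from some requested word.
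\end{enumerate}
Draw all catalogs independently, including each word $A$ independently with
probability $\pi(A)$. We have $\pi(A)M\ge\Delta^W$, and $x$ has at most
$\Delta W(2\Delta)^W$ words in all. By the Chernoff bound, (a) fails with
probability less than $1/4$.

For (b), let $k=\deg(x)$ and fix the index of the chosen catalog on each edge.
Start with the family $\cH$ of all sets of fewer than $n_x$ colors, and reveal
the chosen catalogs one at a time. If $\cH$ is nonempty and the catalog contains
a word that is good for the current $\cH$, request that word. Then delete from
$\cH$ the sets disjoint from it. If $\cH$ is nonempty and there is no such word,
call the step a failure.

By Step~1, a step fails with conditional probability at most
$\exp(-\lambda^4)\le(4M)^{-2}$. So the probability of at least $k/2$ failures is
at most $2^k(4M)^{-k}$. A union bound over the $M^k$ choices of indices shows
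that, with probability at least $1/2$, every choice has fewer than $k/2$
failures. In that case $\cH$ ends empty, since
\[
(2\Delta)^{n_x}(1-\phi)^{k/2}\le\exp\bigl(n_x\ln(2\Delta)-\lambda n_x/4\bigr)<1 .
\]

\mypar{Step 3: the server's choice}
A server $y$ can choose catalogs so that any words taken from them, at most one
per edge, satisfy Hall's condition. Let it choose independently and uniformly,
and write $\theta=\theta_y$. A violation consists of $j\le\theta$ edges and one
word from the chosen catalog of each, with fewer than $j$ different colors in
total. We bound the expected number of violations.

There are at most $(3\theta/j)^j$ sets of $j$ edges, and at most $W^j$ ways to fix
the word lengths. Let $\ell\in[2j,Wj]$ be the total length. To specify the
words, choose $j$ of the $\ell$ positions that include the first occurrence of
each color. This can be done in at most $(3W)^j$ ways. Each chosen position has
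at most $\lambda^3\theta$ possible colors, and each other position then has at
most $j$. By (a), the words all lie in the chosen catalogs with probability at
most $(2\lambda^{-10})^j\theta^{-\ell}$. The expected number of violations with
$j$ edges is therefore at most
\[
\Bigl(\frac{3\theta}{j}\Bigr)^jW^j(3W)^j(2\lambda^{-7})^j
\max_{\ell\ge2j}\Bigl(\frac j\theta\Bigr)^{\ell-j}=\Bigl(\frac{18}{\lambda}\Bigr)^j .
\]
These bounds sum to less than $1$, so some choice has no violation.

By Step~3 and Hall's theorem, Line~4 is possible. The set of colors granted to
$x$ meets every word that $x$ requested. By (b), it has at least $n_x$ elements.
\end{proof}

\begin{definition}
An instance \emph{with pools} has a set $G_x$ of colors for each client $x$. Its
\emph{overlap} is the maximum of $|L_e\cap L_{e'}\cap G_x\cap G_{x'}|$ over
distinct edges $e=xy$ and $e'=x'y$ at a common server. For a power of two
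$\lambda\ge\log^2\Delta$, an $(r,b)$-instance with pools is
\emph{$\lambda$-ready} if
\[
b\ge\lambda^{60},\qquad r=\lambda^{22}b,\qquad
|L_e\cap G_x|\ge r-2\lambda b\ \text{ for all }e=xy,
\]
and its overlap is at most $\lambda^{-54}r$.
\end{definition}

\begin{lemma}[Reducing the server degree]\label{lem:stage}
In $O(\log^*\Delta)$ rounds, one can color part of a $\lambda$-ready
$(r,b)$-instance so that an $(r/2,b/\lambda)$-instance remains, with the same
pools, in which $|L_e\cap G_x|\ge r/4$ for all $e=xy$.
\end{lemma}

\begin{proof}
Let $\sigma=b/\lambda$. Each server \emph{defers} $\sigma$ of its edges, or all
of them if it has fewer. A client \emph{survives} if at least $r/2$ of its edges
are deferred, and \emph{finishes} otherwise. Steps 1--4 color all edges of the
finishing clients in $O(1)$ rounds, and involve no other edges.

\mypar{Step 1: demands}
For an edge $e$ of a finishing client $x$, put $g_e=|L_e\cap G_x|$. The client
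has more than $r/2$ edges that are not deferred. It takes the $r/4$ of them with
the smallest $g_e$, and lets $g^*$ be the largest value among these. At least
$r/4$ of its edges have $g_e\ge g^*$. Define
\[
n_x=\max(0,\;r-g^*+\sigma/4)\le3\lambda b .
\]
If $n_x>0$, call those $r/4$ edges \emph{requesting}.

Let $b_y$ be the number of requesting edges at server $y$. If $b_y>0$, then $y$
also has $\sigma$ deferred edges, so $\deg(y)\ge b_y+\sigma$. By
\eqref{eq:greedy}, a requesting edge $e=xy$ has
\[
|L_e\setminus G_x|\ge r-g^*+b_y+\sigma-1=n_x+b_y+3\sigma/4-1 .
\]
Let $N_e\subseteq L_e\setminus G_x$ have exactly this size, which is at most
$4\lambda b$.

\mypar{Step 2: dealing the pool}
For every edge $e$ of $x$, take $R_e\subseteq L_e\cap G_x$ of size
$\min(g_e,2r)$. Let $t=\lambda^{24}$. We claim that $x$ can deal these sets in
blocks of size $t$ so that, for every selection, any $r-n_x$ of its edges have
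distinct representatives.

Let $I$ be a set of $k\le r-n_x\le g^*-\sigma/4$ edges, and let $Q$ be a set of
fewer than $k$ colors. At least $k/8$ edges of $I$ satisfy
$|R_e\setminus Q|\ge\sigma/4$. Indeed, if $k\le7r/8$ then all of them do, because
$|R_e|\ge r-2\lambda b\ge7r/8+\sigma/4$. If $k>7r/8$, then $I$ contains at least
$r/8$ edges with $g_e\ge g^*$, and these do.

For such an edge, a random block lies inside $Q$ with probability at most
$(1-\sigma/(8r))^t\le\exp(-\lambda/8)$. There are at most
$\Delta^k(2\Delta)^k(2\Delta)^k$ choices of $I$, $Q$ and a selection on $I$. As
$\sum_{k\ge1}(4\Delta^3\exp(-\lambda/64))^k<1$, some deal satisfies Hall's
condition in all these cases. This proves the claim.

\mypar{Step 3: selecting blocks}
Each edge has at least $m=r/(2t)=b/(2\lambda^2)$ blocks. We claim that a server
can select pairwise disjoint blocks whose union contains at most $m/2$ colors of
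each of its sets $N_e$.

Call the sets $R_e$ and $N_e$ at this server \emph{test sets}. There are at most
$2b$ of them, each of size at most $2r$. The overlap bound gives
\[
\sum_{e,e'}|R_e\cap R_{e'}|\le2br+b^2\lambda^{-54}r\le2b^2\lambda^{-54}r .
\]
The left side is the sum, over all colors, of the squared number of sets $R_e$
containing the color. By Cauchy--Schwarz, each test set $X$ therefore has
$\sum_e|R_e\cap X|\le2br\lambda^{-27}$.

Go through the edges in order. Stop if some test set contains more than $m/2$
selected colors. Otherwise select a uniformly random block among those of the
current edge $e$ that are disjoint from all earlier selections. Since $R_e$ is a
test set, at least $m/2$ blocks qualify.

So this step adds at most $t$ selected colors to $X$, and at most
$2|R_e\cap X|/m$ in conditional expectation. These expectations sum to at most
$8b\lambda^{-3}\le m/4$. By the Chernoff bound, $X$ ever receives more than $m/2$
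colors with probability at most
$\exp(-m/(12t))=\exp(-b/(24\lambda^{26}))<1/(2b)$. Hence some run never exceeds
the limit, which proves the claim.

\mypar{Step 4: requests}
Delete from each $N_e$ all colors in the blocks selected by its server. At most
$m/2\le\sigma/4$ colors are lost. For a server with $b_y>0$, put
$\theta_y=b_y+\sigma/4\le b$. Then
\[
n_x-1+(1+\lambda^{-2})\theta_y\le n_x-1+b_y+\sigma/2\le|N_e|\le4\lambda b\le\lambda^3\theta_y .
\]
Also $r/4\ge\lambda^{20}n_x$. So Lemma~\ref{lem:request} applies to the
requesting edges.

Client $x$ colors $n_x$ edges with different granted colors. It colors its other
$r-n_x$ edges with distinct representatives of their blocks, which exist by
Step~2. At $x$, the grants lie outside $G_x$ and the blocks lie inside it. At a
server, the grants are distinct, and the blocks are disjoint from each other and
from the grants. So the coloring is proper.

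\mypar{Step 5: the survivors}
Each surviving client sets aside $r/2$ deferred edges. Its other edges have
slack $r/2$, and Lemma~\ref{lem:halve} colors them in $O(\log^*\Delta)$ rounds.
Only deferred edges remain, so an $(r/2,\sigma)$-instance is left. A remaining
list has lost at most $r/2$ colors at its client and at most $b$ at its server.
Hence $|L_e\cap G_x|\ge r-2\lambda b-r/2-b\ge r/4$.
\end{proof}

The next lemma makes an instance ready again. Each client keeps a sparse part of
its pool and colors most of its edges without touching that part.

\begin{lemma}[Thinning the pools]\label{lem:thin}
Consider a $(d,b)$-instance with pools, with overlap at most $\omega$ and
$|L_e\cap G_x|\ge d/2$ for all $e=xy$. Let $\lambda\ge\log^2\Delta$ be a power of
two and let $r=\lambda^{22}b$. Suppose that $4r\le d\le\lambda^{100}b$. In
$O(\log^*\Delta)$ rounds, one can color some edges and choose new pools $G'_x$ so
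that an $(r,b)$-instance remains, with $|L_e\cap G'_x|\ge r-2\lambda b$ for all
$e=xy$ and overlap at most $32(r/d)^2\omega+\lambda$.
\end{lemma}

\begin{proof}
Take the sets $\Gamma_i$ of Lemma~\ref{lem:family} with $p=4r/d$. Split their
$\Delta^9$ indices into $\Delta^5$ ranges of length $\Delta^4$, one for each label
from Fact~\ref{fact:linial}.

Client $x$ considers the sets $L_e\cap G_x$ for its edges $e=xy$, and the sets
$L_e\cap L_{e'}\cap G_x\cap G_{x'}$ for all other edges $e'=x'y$ at their
servers. These are at most $\Delta+\Delta^2$ sets, each with at most $4\Delta$
exceptional indices. So the range of $x$ contains an index $i$ that is
exceptional for none of them. Put $G'_x=G_x\cap\Gamma_i$.

Clients with a common server have different labels, and hence different indices.
By Lemma~\ref{lem:family}, the new overlap is at most $2p^2\omega+\lambda$, and
$|L_e\cap G'_x|\ge pd/4=r$ for every edge.

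Now $x$ deletes colors from $G'_x$, one at a time, until the $r$-th largest of
the numbers $|L_e\cap G'_x|$ equals $r-\lambda b$. It sets aside $r$ edges with
the largest values. Each of its other $d-r$ edges satisfies
\[
|L_e\setminus G'_x|\ge(d-r)+\lambda b+\deg(y)-1 .
\]
Lemma~\ref{lem:lopsided}, with $D=d-r$ and $s=\lambda b$, colors these edges from
the sublists $L_e\setminus G'_x$ in $O(\log^*\Delta)$ rounds. An edge that was
set aside loses colors of $G'_x$ only at its server, and so loses at most $b$.
\end{proof}

Let $\lambda_0$ be the least power of two that is at least $\log^2\Delta$.

\begin{lemma}\label{lem:unbalanced}
A $(\lambda_0^{77}b,\,b)$-instance with $b\ge\lambda_0^{60}$ can be colored in
$O(\log\log\Delta\cdot\log^*\Delta)$ rounds.
\end{lemma}

\begin{proof}
Let $d=\lambda_0^{77}b$. Truncate the lists so that \eqref{eq:greedy} holds with
equality, and let every pool be the whole palette. The overlap is at most $2d$.
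Apply Lemma~\ref{lem:thin} with $\lambda=\lambda_0$. The new overlap is at most
$64\lambda_0^{-55}r+\lambda_0\le\lambda_0^{-54}r$, so the instance is
$\lambda_0$-ready.

A \emph{stage} starts from a $\lambda$-ready $(r,b)$-instance. Apply
Lemma~\ref{lem:stage} and put $b'=b/\lambda$. Let $\lambda'$ be the largest power
of two with
\[
\lambda'\le\min\bigl(\lambda^{1.01},\,(b')^{1/60}\bigr).
\]
Since $b'\ge\lambda^{59}$, we have $\lambda'\ge\sqrt\lambda$.

If $\lambda'<\log^2\Delta$, then $b'<(2\log^2\Delta)^{60}$, and the client degree
is at most $\lambda^{23}b'\le(b')^2$. In this case Lemma~\ref{lem:halve} with
slack $0$ colors the rest in $O(\log\log\Delta\cdot\log^*\Delta)$ rounds.

Otherwise put $r'=(\lambda')^{22}b'$, so that
$r'/r=(\lambda'/\lambda)^{22}/\lambda\le\lambda^{-0.78}$. Apply
Lemma~\ref{lem:thin} with parameter $\lambda'$ to the $(r/2,b')$-instance. Its
hypotheses hold, because $4r'\le r/2\le(\lambda')^{46}b'$. The new overlap is at
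most
\[
128\,(r'/r)\,\lambda^{-54}r'+\lambda'
=\frac{128}{\lambda}\Bigl(\frac{\lambda'}{\lambda}\Bigr)^{76}(\lambda')^{-54}r'+\lambda'
\le(\lambda')^{-54}r' .
\]
So the instance is $\lambda'$-ready and the next stage can begin.

Each stage takes $O(\log^*\Delta)$ rounds. Call a stage \emph{capped} if
$(b')^{1/60}<\lambda^{1.01}$. After a capped stage, $\lambda'\ge(b')^{1/61}$, so
the next stage multiplies $\log b$ by at most $60/61$. Hence there are
$O(\log\log\Delta)$ capped stages. A capped stage multiplies $\log\lambda$ by at
least $1/2$, and any other stage multiplies it by at least $1.005$. Since
$1\le\log\lambda\le\log\Delta$, there are $O(\log\log\Delta)$ stages in all.
\end{proof}

\section{Edge coloring on general graphs}\label{sec:general}

It remains to produce the imbalance that Lemma~\ref{lem:unbalanced} needs. We do
this by doubling the ratio of client degree to server degree
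$O(\log\log\Delta)$ times.

\begin{lemma}[Doubling the imbalance]\label{lem:double}
Consider a $(d,b)$-instance with $d\ge4$, $b\ge16$ and $d=\Omega(b)$. In
$O(\log\log(4+d/b)\cdot\log^*\Delta)$ rounds, one can color some edges so that a
$(d/4,b/8)$-instance remains.
\end{lemma}

\begin{proof}
Join two clients if they have a common server, with weight equal to the number
of common servers. The total weight at a client is at most $db$, and the labels
of Fact~\ref{fact:linial} color this graph properly. Fact~\ref{fact:defective}
with $\delta=1/64$ splits the clients into $O(1)$ classes in $O(\log^*\Delta)$
rounds.

Call an edge $xy$ \emph{crowded} if $y$ has more than $b/16$ neighbors in the
class of $x$. A crowded edge contributes at least $b/16$ to the weight from $x$
to its own class. So $x$ has at most $d/4$ crowded edges.

Process the classes in turn. A server is \emph{full} once at least $b/16$ of its
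edges are \emph{retained}. If a client, at its turn, has $d/4$ uncrowded edges to
servers that are not full, it retains $d/4$ of them. Otherwise it has at least
$d/2$ edges to full servers, and it \emph{marks} $d/4$ of them. One class adds at
most $b/16$ retained edges to a server, so no server ends with more than $b/8$.
The retained edges therefore form a $(d/4,b/8)$-instance.

The edges that are neither retained nor marked have slack $d/4$.
Lemma~\ref{lem:halve} colors them in $O(\log^*\Delta)$ rounds. Next, if
$d/4>u_0b$, use Lemma~\ref{lem:lopsided} with $s=u_0b$ to color all but $u_0b$ of
the marked edges at each client that has marked edges. The remaining marked edges
have maximum degree $O(b)$. They have slack $b/16$ because their servers are
full, so Lemma~\ref{lem:halve} colors them in $O(\log^*\Delta)$ rounds.
\end{proof}

\begin{theorem}[Formal version of Theorem~\ref{thm:main}]\label{thm:formal}
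There is a deterministic LOCAL algorithm that properly colors the edges of any
$n$-vertex graph of maximum degree at most $\Delta$ with $2\Delta-1$ colors in
\[
O\bigl(\log\log\Delta\cdot\log\log\log\Delta\cdot\log^*\Delta+\log^*n\bigr)
\]
rounds.
\end{theorem}

\begin{proof}
Apply Fact~\ref{fact:defective} with unit weights and $\delta=\eta_0^3/10$. This
gives $p=O(1)$ vertex classes. Let $d$ be the largest power of two that is at
most $\delta\Delta/p$.

For each pair of classes $i<j$ we form two bipartite \emph{pieces} from the edges
between them. In the first, the clients are the vertices of class $i$ with at
least $d$ such edges, and the piece consists of all those edges. In the second,
the clients are the vertices of class $j$ with at least $d$ of the remaining
edges between the two classes, and the piece consists of those edges. An edge in
no piece is a \emph{leftover}. A vertex has at most $\delta\Delta$ leftovers
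inside its class and fewer than $d$ to each other class, so at most
$2\delta\Delta$ in all.

We color the leftovers first. Orient them from smaller to larger label. Split
each vertex into a client holding its outgoing edges and a server holding its
incoming edges. Lemma~\ref{lem:deal} colors this bipartite graph with
$s=\lceil2\delta\Delta/\eta_0^3\rceil=\lceil\Delta/5\rceil$ colors. In the
original graph each color class has maximum degree $2$. Refining each class by
Fact~\ref{fact:linial} gives a proper coloring of the leftovers with
$3s\le2\Delta-1$ colors.

Then we color the $O(1)$ pieces one after another. Give each edge of the current
piece all colors of $[2\Delta-1]$ that no adjacent edge has. An edge has at most
$2\Delta-2$ adjacent edges, so \eqref{eq:greedy} holds. Each client sets aside
$d$ edges. The other edges have slack $d=\Omega(\Delta)$, and
Lemma~\ref{lem:halve} colors them. What remains is a $(d,b)$-instance, where $b$
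is the least power of two that is at least $\Delta$.

Apply Lemma~\ref{lem:double} until the ratio of the two parameters equals
$\lambda_0^{77}$. This takes $O(\log\log\Delta)$ applications, each of
$O(\log\log\log\Delta\cdot\log^*\Delta)$ rounds. Both parameters stay at least
$\Delta/\log^{O(1)}\Delta\ge\lambda_0^{60}$. Lemma~\ref{lem:unbalanced} now
finishes the piece.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:n}]
The deterministic bound follows from $\Delta<n$. For $\Delta\ge\log^2n$, the
algorithm of Elkin, Pettie and Su \cite{EPS15} computes a
$(3/2)\Delta$-edge coloring in $O(\log^*n)$ rounds with high probability. For
smaller $\Delta$, use Theorem~\ref{thm:formal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fewer}]
Jakob, Maus and Schager \cite{JMS25} compute a $(2\Delta-2)$-edge coloring in
$O(\log n)+T$ rounds deterministically, and in $O(\log\log n)+T'$ rounds with
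randomness. Here $T$ and $T'$ are the deterministic and randomized complexities
of $(2\Delta'-1)$-edge coloring on $n$-vertex graphs of maximum degree
$\Delta'=\Delta-1$. By Corollary~\ref{cor:n}, the terms $T$ and $T'$ are of lower
order. The matching lower bounds hold already for constant $\Delta$
\cite{CHLPU20}.
\end{proof}

\section{Supporting lemmas}

\begin{lemma}[A form of the Lov\'asz local lemma]\label{lem:lll}
Consider finitely many events, where each event $A$ is determined by a nonempty
set $v(A)$ of mutually independent variables. Suppose that, for some
$0<\gamma\le1$, every variable $z$ satisfies
\[
\sum_{A:\,z\in v(A)}\exp(\gamma|v(A)|)\Pr[A]\le\gamma/2 .
\]
Then with positive probability none of the events occurs.
\end{lemma}

\begin{proof}
Put $x_A=\exp(\gamma|v(A)|)\Pr[A]\le1/2$. The values $x_B$ of the events $B$ that
share a variable with $A$ sum to at most $\gamma|v(A)|/2$. Since
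$1-x\ge\exp(-2x)$ on $[0,1/2]$, we get
$x_A\prod_B(1-x_B)\ge x_A\exp(-\gamma|v(A)|)=\Pr[A]$. This is the hypothesis of
the general local lemma \cite[Lemma~5.1.1]{AS16}.
\end{proof}

\begin{lemma}[Sets for thinning]\label{lem:family}
For each $p\in(0,1]$ there are sets
$\Gamma_1,\dots,\Gamma_{\Delta^9}\subseteq[2\Delta-1]$ with the following
property. Each $S\subseteq[2\Delta-1]$ has at most $4\Delta$ \emph{exceptional}
indices, and any distinct indices $i,j$ that are not exceptional satisfy:
\begin{enumerate}
\item[(a)] $|\Gamma_i\cap S|\ge p|S|/2$, provided that $p|S|\ge\log^2\Delta$;
\item[(b)] $|\Gamma_i\cap\Gamma_j\cap S|\le2p^2|S|+\log^2\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each color into each set independently with probability $p$. Fix $S$. Call a
single index bad if it violates (a), and a pair of indices bad if it violates
(b). By the Chernoff bounds, each is bad with probability at most
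$\exp(-\log^2\Delta/8)\le\Delta^{-30}$. There are at most $\Delta^{18}$ singletons
and pairs, and disjoint ones are independent. So $2\Delta$ pairwise disjoint bad
ones exist with probability at most $\Delta^{-24\Delta}$.

By a union bound over the fewer than $2^{2\Delta}$ sets $S$, there is a family
for which this happens for no $S$. For each $S$, take a maximal disjoint
collection of bad singletons and pairs, and declare its indices exceptional.
\end{proof}

All vertices use the lexicographically first such family, and the same rule for
the exceptional indices. No communication is needed for this.

\section{Regarding implementation}

Our results concern locality only. The menus of Lemma~\ref{lem:request} are very
large, vertices find them by exhaustive search, and we have not tried to reduce
the exponents of $\lambda$. We make no claim about small messages or efficient
local computation.

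Two questions about locality remain. The first is whether the result extends to
$(\deg+1)$-list edge coloring, as the algorithm of \cite{BBKO22} does. Our proof
uses the common palette, in Theorem~\ref{thm:formal}, to reach instances whose
clients all have degree $\Omega(\Delta)$. The second is whether $O(\log^*n)$
rounds suffice for $2\Delta-1$ colors. The factor $\log\log\Delta$ enters our
bound when we build the initial imbalance, in the number of stages, and in the
final halvings. An $O(\log^*n)$ algorithm would have to avoid all three.

\end{document}
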